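\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\mathsf g}
\newcommand{\sS}{\mathcal S}
\newcommand{\sP}{\mathcal P}
\newcommand{\sJ}{\mathcal J}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The $L^p$ Busemann intersection inequality\\ via spectral gauges of random vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
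\maketitle

\begin{abstract}
  We prove that, for every $p\in(-1,0)$, centred ellipsoids have the
  largest $L^p$-intersection body among sets of given volume in
  $\R^d$, and that they are the only bounded maximisers. The
  inequality was known when $d/|p|$ is an integer. We write the $p$th
  moment as a spectral mixture of generalised quantiles and prove a
  rearrangement inequality for all mixtures whose weight is monotone
  to a sufficiently high order. The same tool yields a
  Blaschke--Santal\'o inequality for averages of floating bodies and
  a symmetrisation inequality for the $k$-plane transform with
  noninteger exponents.

  Keywords: Busemann intersection inequality; floating body; $k$-plane
  transform; $L^p$-intersection body; quantile; rearrangement

  MSC 2020: Primary: 52A40, Secondary: 26D15, 44A12, 60D05
\end{abstract}

\section{Introduction}

Moments of linear functionals link several classical constructions of
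convex geometry. For a random vector $\xi$ in $\R^d$, $d\geq2$, and a
nonzero $p>-1$, let
\begin{equation}\label{eq:Ip}
  I_p\xi=\big\{u\in\R^d:\ \|\ip\xi u\|_p\leq1\big\},
  \qquad \|\beta\|_p=(\E|\beta|^p)^{1/p},
\end{equation}
and write $I_pK$ if $\xi$ is uniformly distributed on $K$. For
$p\geq1$, this is the polar of the $L^p$-centroid body. Lutwak and
Zhang \cite{LZ} showed that, given the volume of $K$, its volume is
maximal for centred ellipsoids; the limit $p\to\infty$ is the
Blaschke--Santal\'o inequality. As $p\downarrow-1$, a dilate of $I_pK$
tends to the intersection body of $K$, for which the same extremal
property is Busemann's intersection inequality \cite{Bus}.

For $p<1$, the set $I_pK$ is known, up to normalisation and the sign of
the index, as the $L^p$-intersection body, see \cite{GG,HL,YY}. It is
convex if $K$ is convex and origin symmetric \cite{Berck}, but not in
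general. Adamczak, Paouris, Pivovarov and Simanjuntak \cite{APPS}
proved the volume inequality for $p\in[0,1)$, and for $p\in(-1,0)$
provided that $d/|p|$ is an integer. The latter condition selects the
exponents $-d/(d+1),-d/(d+2),\dots$ It allows one to expand a power of
an expectation using independent copies of $\xi$ and then to apply the
inequality of Rogers \cite{Rog} and Brascamp, Lieb and Luttinger
\cite{BLL}. To the best of our knowledge, the other negative exponents
have remained open.

In this paper we prove the inequality for all $p\in(-1,0)$ and all
densities, and determine the cases of equality among bounded sets, see
Theorem~\ref{th:main}. The view of quantile bodies as building blocks follows Molchanov and
Turin \cite{MT}. They generate convex bodies by applying a
law-determined functional to the projections $\ip\xi u$, and study
these bodies by decomposing the functional into quantile-type blocks
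with a spectral weight. Polynomial weights correspond to maxima of
independent copies. We consider similar mixtures for functionals that are
not subadditive, and show that for volume inequalities the weight need
not be a polynomial: it suffices that its primitive has $d$ nonnegative
derivatives.

Section~\ref{sec:gauges} introduces generalised quantiles and their
spectral mixtures. In Section~\ref{sec:sets} these gauges are applied
to random vectors, and the volume of the resulting star set is written
as a single integral.

Section~\ref{sec:rearr} contains the main new ingredient, an identity
for the derivative of such an integral when mass slides towards a
hyperplane. It involves two auxiliary copies of the variable of
integration, and all its terms have the same sign. Related ideas occur
in the work of Bezdek and Connelly \cite{BC}, who add two dimensions in
the Kneser--Poulsen problem, and of Bennett, Carbery and Tao
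\cite{BCT}, who extend monotonicity formulas for sliding Gaussians from
integer to real exponents. Rearrangement inequalities under a
second-order condition (supermodularity) are treated in \cite{BH}. The
procedure of sliding and merging intervals is that of \cite{Rog,BLL};
it was applied to intersection bodies in \cite{MSY}.

Section~\ref{sec:appl} gives the applications. Besides
$L^p$-intersection bodies, it deals with polars of convex floating
bodies and with the $k$-plane transform. For the latter, the
symmetrisation inequality known for integer exponents $q$ from
\cite{Chr,BL} is extended to all real $q\in[k+1,d+1]$. This confirms a
conjecture of Baernstein and Loss \cite{BL} for $k=2$ and
$q\in[3,d+1]$. The paper ends with some open questions.

\section{Gauges of random variables}\label{sec:gauges}

\subsection{Generalised quantiles}

By a \emph{gauge} we mean a function $\g$ of a real random variable
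$\beta$, with values in $[0,\infty]$, which depends only on the
distribution of $\beta$ and satisfies $\g(c\beta)=|c|\g(\beta)$ for
$c\neq0$. Subadditivity is not required.

\begin{definition}
  A \emph{kernel} is an even function $\psi:\R\to[0,\infty]$ which is
  nonincreasing on $\R_+=[0,\infty)$. The \emph{$\psi$-quantile} at
  level $s>0$ is the gauge
  \[
    \g_s(\beta)=\inf\{\lambda>0:\ \E\psi(\beta/\lambda)>s\},
    \qquad \inf\emptyset=\infty.
  \]
\end{definition}

If $\psi=\one_{[-1,1]}$ and $s<1$, then $\g_s(\beta)$ is an
$s$-quantile of $|\beta|$. If $\psi(t)=|t|^p$ with $p<0$, then
$\g_s(\beta)=s^{1/|p|}\|\beta\|_p$.

\subsection{Spectral gauges}

Denote by $\sP_n$ the family of $\Phi\in C^n(\R_+)$ such that
$\Phi,\Phi',\dots,\Phi^{(n)}$ are nonnegative, and let $\Phi(\infty)$
be the limit of $\Phi$ at infinity. For $\Phi\in\sP_1$ with
$\Phi(0)=0$, the \emph{spectral gauge} $\g_\Phi$ is given by
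\begin{equation}\label{eq:spec}
  \g_\Phi(\beta)^{-d}=\int_0^\infty \g_s(\beta)^{-d}\,\Phi'(s)\dd s,
\end{equation}
where $0\cdot\infty=0$. This is an analogue of the spectral sublinear
expectations in \cite{MT}, with the power $-d$ chosen to suit volume
computations.

\begin{example}[Maxima of independent copies]
  Let $\psi=\one_{[-1,1]}$ and $\Phi(s)=s^n$ for an integer $n\geq1$.
  Then $\g_\Phi(\beta)^{-d}=\E\max(|\beta_1|,\dots,|\beta_n|)^{-d}$ for
  independent copies $\beta_i$ of $\beta$. In the terminology of
  \cite{MT}, $\g_\Phi$ is the maximum extension of $\|\cdot\|_{-d}$. A
  noninteger $n$ plays the role of a fractional number of copies.
\end{example}

\begin{example}[Negative moments]\label{ex:moment}
  Let $\psi(t)=|t|^p$ with $p\in(-1,0)$. Since $d/|p|>d$, we can choose
  $r\in(d,d/|p|)$. For $s_0>0$, the function $\Phi(s)=(s-s_0)_+^r$
  belongs to $\sP_d$, and
  \begin{equation}\label{eq:C}
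    \g_\Phi(\beta)^{-d}=C\,\|\beta\|_p^{-d},\qquad
    C=\int_{s_0}^\infty s^{-d/|p|}\Phi'(s)\dd s\in(0,\infty).
  \end{equation}
  So each of these moments is a multiple of a spectral gauge with
  $\Phi\in\sP_d$.
\end{example}

\section{Star sets generated by gauges}\label{sec:sets}

A gauge $\g$ and a random vector $\xi$ in $\R^d$ generate the star set
\[
  \sS(\xi)=\{u\in\R^d:\ \g(\ip\xi u)\leq1\}.
\]
For a convex gauge, this is the polar of the set constructed in
\cite[Sec.~4]{MT}. We write $\sS_s$ and $\sS_\Phi$ for the sets
generated by $\g_s$ and $\g_\Phi$. For every invertible matrix $A$,
\begin{equation}\label{eq:equiv}
  \sS(A\xi)=(A^{\top})^{-1}\sS(\xi).
\end{equation}
Let $V_d$ be the Lebesgue measure and $\omega_d$ the volume of the unit
ball in $\R^d$.

\begin{proposition}\label{prop:vol}
  For each kernel $\psi$ and $\Phi\in\sP_1$ with $\Phi(0)=0$,
  \[
    V_d(\sS_\Phi(\xi))=\int_0^\infty V_d(\sS_s(\xi))\Phi'(s)\dd s
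    =\int_{\R^d}\Phi\big(\E\psi(\ip\xi u)\big)\dd u .
  \]
\end{proposition}
\begin{proof}
  In polar coordinates,
  $V_d(\sS(\xi))=d^{-1}\int_{S^{d-1}}\g(\ip\xi\theta)^{-d}\dd\theta$,
  so the first equality follows from \eqref{eq:spec} and Tonelli's
  theorem. For each unit vector $\theta$, the set of $t>0$ with
  $\E\psi(t\ip\xi\theta)>s$ is an interval with endpoints $0$ and
  $1/\g_s(\ip\xi\theta)$. Hence $V_d(\sS_s(\xi))$ is the volume of
  $\{u:\E\psi(\ip\xi u)>s\}$, and integration over $s$ gives the second
  equality.
\end{proof}

\section{A rearrangement inequality}\label{sec:rearr}

\subsection{An identity for sliding ridge functions}

Fix $m\geq1$ and a positive definite $m\times m$ matrix $Q$, and put
$\gamma(u)=e^{-\ip{Qu}u}$. Given $b_j=(a_j,c_j)\in\R^m\times\R$,
$j=1,\dots,n$, define
\[
  r_j=r_j(t,u,z,z')=(\ip{a_j}u-tc_j)^2+\ip{a_j}z^2+\ip{a_j}{z'}^2,
  \qquad t\in\R,\quad u,z,z'\in\R^m .
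\]
Below, $I$ runs through the subsets of $\{1,\dots,n\}$ with
$1\leq|I|\leq m+1$.

\begin{lemma}\label{lem:id}
  There are numbers $D_I\geq0$, depending only on $Q$ and
  $b_1,\dots,b_n$, with $D_I=\det(b_j:j\in I)^2$ for $|I|=m+1$, such
  that the following holds. If $\Phi\in C^{m+1}(\R)$ and
  $F_1,\dots,F_n\in C^1(\R_+)$ have compact supports, then
  \[
    h(t)=\int_{\R^m}\Phi\Big(\sum_jF_j\big((\ip{a_j}u-tc_j)^2\big)\Big)
    \gamma(u)\dd u
  \]
  is continuously differentiable, and
  \begin{equation}\label{eq:id}
    h'(t)=-\frac{2t}{\pi^m}\sum_ID_I\int_{\R^{3m}}
    \Phi^{(|I|)}\Big(\sum_jF_j(r_j)\Big)\prod_{j\in I}\big(-F_j'(r_j)\big)
    \,\gamma(u)\gamma(z)\gamma(z')\dd u\dd z\dd z'.
  \end{equation}
\end{lemma}
\begin{proof}
  For $w\in\R_+^n$, consider the matrices
  \[
    A=Q+\sum_jw_ja_ja_j^\top,\qquad
    \tilde A=\begin{pmatrix}Q&0\\0&0\end{pmatrix}+\sum_jw_jb_jb_j^\top .
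  \]
  The first summand of $\tilde A$ is a sum of $m$ matrices of the form
  $ee^\top$. Therefore, the Cauchy--Binet formula yields
  \begin{equation}\label{eq:CB}
    \det\tilde A=\sum_ID_I\prod_{j\in I}w_j,
  \end{equation}
  where the coefficients $D_I$ have the stated properties.

  For a function $H$ on $\R_+^n$, let
  $h_H(t)=\int H(r(t,u,0,0))\gamma(u)\dd u$, where
  $r=(r_1,\dots,r_n)$. First take $H(r)=e^{-\ip wr}$. The integrand is
  then $e^{-\ip{\tilde Av}v}$ with $v=(u,-t)$. The minimum of
  $\ip{\tilde Av}v$ over $u$ is $t^2$ times the Schur complement
  $\det\tilde A/\det A$, whence
  \[
    h_H(t)=\frac{\pi^{m/2}}{\sqrt{\det A}}
    \exp\Big(-t^2\frac{\det\tilde A}{\det A}\Big),\qquad
    h_H'(t)=-2t\,\frac{\det\tilde A}{\det A}\,h_H(t).
  \]
  In the last expression, substitute \eqref{eq:CB} and
  \[
    \frac1{\det A}=\frac1{\pi^m}\int_{\R^{2m}}
    e^{-\ip{Az}z-\ip{Az'}{z'}}\dd z\dd z'.
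  \]
  Since $H\prod_{j\in I}w_j=(-1)^{|I|}\partial_IH$, where
  $\partial_I=\prod_{j\in I}\partial/\partial r_j$, we arrive at
  \begin{equation}\label{eq:idH}
    h_H'(t)=-\frac{2t}{\pi^m}\sum_I(-1)^{|I|}D_I\int_{\R^{3m}}
    (\partial_IH)(r)\,\gamma(u)\gamma(z)\gamma(z')\dd u\dd z\dd z'.
  \end{equation}
  Both sides are linear in $H$, so \eqref{eq:idH} holds for all real
  polynomials in $e^{-r_1},\dots,e^{-r_n}$.

  Now let $H(r)=\Phi(\sum_jF_j(r_j))$. The indices in $I$ are distinct,
  and so $\partial_IH=\Phi^{(|I|)}(\sum_jF_j)\prod_{j\in I}F_j'$. As
  $F_j$ has compact support, $F_j(x)=G_j(e^{-x})$ with
  $G_j\in C^1([0,1])$. Approximate each $G_j$ by polynomials in
  $C^1([0,1])$, and $\Phi$ by polynomials in $C^{m+1}$ on a large
  compact interval. This produces polynomials $H_l$ in
  $e^{-r_1},\dots,e^{-r_n}$ such that $H_l\to H$ and
  $\partial_IH_l\to\partial_IH$ uniformly on $\R_+^n$. Hence
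  $h_{H_l}\to h$, the right-hand sides of \eqref{eq:idH} converge
  locally uniformly in $t$, and \eqref{eq:id} follows.
\end{proof}

\subsection{Symmetrisation of fibres}

A \emph{profile} is a nonincreasing function $\Psi\in C^1(\R_+)$ with
compact support. Fix a profile $\Psi$ and $\Phi\in\sP_{m+1}$. For a
finite measure $\nu$ with compact support in $\R^m\times\R$, let
\[
  J(\nu)=\int_{\R^m}\Phi\Big(\int\Psi\big((\ip au-y)^2\big)\,
  \nu(\mathrm da,\mathrm dy)\Big)\gamma(u)\dd u,\qquad
  M(\nu)=\int xx^\top\nu(\mathrm dx).
\]
For a nonnegative function $f$ on $\R^m\times\R$, denote by
$f^\sharp(a,\cdot)$ the symmetric decreasing rearrangement of
$f(a,\cdot)$.

\begin{theorem}\label{th:fibre}
  Let $\lambda$ be a finite measure on $\{a\in\R^m:|a|\leq R\}$, and
  let $f\geq0$ be a bounded Borel function vanishing for $|y|>R$. Put
  $\nu=f(a,y)\lambda(\mathrm da)\dd y$ and
  $\nu^\sharp=f^\sharp(a,y)\lambda(\mathrm da)\dd y$. Then
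  \begin{equation}\label{eq:fibre}
    J(\nu^\sharp)-J(\nu)\geq
    \kappa\big(\det M(\nu)-\det M(\nu^\sharp)\big)\geq0,
  \end{equation}
  where $\kappa=\omega_me^{-2\|Q\|}\alpha^{m+1}\sigma/m!$ and
  \begin{equation}\label{eq:const}
    \alpha=\min_{[0,16R^2]}(-\Psi'),\qquad
    \sigma=\inf\big\{\Phi^{(m+1)}(s):\ s\geq\Psi(16R^2)\,\nu(\R^{m+1})\big\}.
  \end{equation}
\end{theorem}
\begin{proof}
  \textsl{Sliding.} Consider measures of the form
  \[
    \nu_t=\sum_{j=1}^n\frac{p_j}{2l_j}\,\delta_{a_j}\otimes
    \one_{[tc_j-l_j,\,tc_j+l_j]}(y)\dd y,\qquad t\in[0,1],
  \]
  where $p_j,l_j>0$, $|a_j|\leq R$, $|c_j|+l_j\leq R$, and
  $\sum_jp_j=\nu(\R^{m+1})$. Extend $\Phi$ to a $C^{m+1}$ function on
  $\R$. Then $J(\nu_t)$ is the function $h(t)$ of Lemma~\ref{lem:id}
  with
  \[
    F_j(s^2)=\frac{p_j}{2l_j}\int_{-l_j}^{l_j}\Psi((s-y)^2)\dd y,
    \qquad s\geq0 .
  \]
  Differentiation in $s$ gives
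  \[
    F_j'(s^2)=p_j\,\frac{\Psi((s+l_j)^2)-\Psi((s-l_j)^2)}{4sl_j}
    =p_j\int_0^1\Psi'\big((s-l_j)^2+4sl_j\tau\big)\dd\tau .
  \]
  Thus $F_j$ is nonnegative, nonincreasing, compactly supported and
  $C^1$ on $\R_+$. In particular, all integrands in \eqref{eq:id} are
  nonnegative.

  Keep only the terms with $|I|=m+1$, and integrate only over the
  region $|u|\leq1$, $|z|^2+|z'|^2\leq1$, which has volume
  $\omega_m\pi^m/m!$. There $r_j\leq5R^2$, so that
  $\sqrt{r_j}+l_j\leq4R$. Hence $-F_j'(r_j)\geq\alpha p_j$ and
  $F_j(r_j)\geq\Psi(16R^2)p_j$, while
  $\gamma(u)\gamma(z)\gamma(z')\geq e^{-2\|Q\|}$. It follows that
  \[
    h'(t)\leq-2t\kappa\Delta,\qquad
    \Delta=\sum_{|I|=m+1}\det(b_j:j\in I)^2\prod_{j\in I}p_j
    =\det\sum_jp_jb_jb_j^\top\geq0 .
  \]
  On the other hand, $M(\nu_t)$ is obtained from
  $\sum_jp_j(a_j,tc_j)(a_j,tc_j)^\top$ by adding $\sum_jp_jl_j^2/3$ to
  the last diagonal entry. Therefore, $\det M(\nu_t)-t^2\Delta$ does
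  not depend on $t$. We conclude that, as $t$ decreases,
  \begin{equation}\label{eq:mono}
    \det M(\nu_t)\ \text{does not increase and}\
    J(\nu_t)+\kappa\det M(\nu_t)\ \text{does not decrease.}
  \end{equation}

  \textsl{Merging.} Suppose that $\lambda$ has finite support and each
  $f(a,\cdot)$ is a step function. Up to finitely many points,
  $f(a,\cdot)=\sum_ih_{a,i}\one_{E_{a,i}}$, where $h_{a,i}>0$ and the
  sets $E_{a,i}$, nested in $i$, are finite unions of disjoint compact
  intervals in $[-R,R]$. The rearrangement $f^\sharp(a,\cdot)$ is
  obtained by replacing each $E_{a,i}$ with the centred interval of the
  same length.

  Write $\nu$ as $\nu_1$, using one index $j$ for each interval of each
  $E_{a,i}$. Decrease $t$ until two intervals of the same set $E_{a,i}$
  touch. Merge all such touching intervals, which does not change the
  measure, and restart with the current centres and $t=1$. Every
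  restart reduces the number of intervals. Eventually each $E_{a,i}$ is
  a single interval, and decreasing $t$ to zero produces $\nu^\sharp$.
  Now \eqref{eq:fibre} follows from \eqref{eq:mono}.

  \textsl{Approximation.} In general, approximate $f$ in
  $L^1(\lambda\otimes\mathrm dy)$ by functions
  $\sum_k\one_{A_k}(a)g_k(y)$, where $\{A_k\}$ is a finite partition of
  the ball into Borel sets of small diameter and $g_k\geq0$ are step
  functions supported in $[-R,R]$. Rearrangement is a contraction in
  $L^1$ on each fibre \cite[Th.~3.5]{LL}, so the rearranged functions
  approximate $f^\sharp$. Replace $\lambda$ on $A_k$ by an atom of the
  same mass at a point of $A_k$, and rescale to restore the total mass
  of $\nu$ (which we may assume to be positive). The resulting measures
  and their rearrangements have supports in a fixed compact set and
  converge weakly to $\nu$ and $\nu^\sharp$. Both $M$ and, by dominated
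  convergence, $J$ are continuous along these sequences.
\end{proof}

\begin{remark}
  For $m\geq2$, convexity of $\Phi$ is not the right condition. Let
  $N(u)$ count how many of three pairwise nonparallel strips in the
  plane contain $u$. Then $\int(N-1)_+$ is the sum of the areas of the
  pairwise intersections, which is unaffected by translating the
  strips, minus the area of the triple intersection. Centring the
  strips therefore \emph{minimises} this integral.
\end{remark}

\subsection{Symmetric decreasing rearrangement}

For a nonnegative integrable $f$ on $\R^d$, let $f^*$ be its symmetric
decreasing rearrangement, and let $M(f)=\int xx^\top f(x)\dd x$. If
$\xi$ has density $f$, then $\xi^*$ denotes a random vector with
density $f^*$. We use the fact that some sequence of iterated Steiner
symmetrals of $f$, taken with respect to hyperplanes through the
origin, converges to $f^*$ in $L^1$, see \cite{Vol}.

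\begin{theorem}\label{th:rearr}
  Let $\psi$ be a kernel, $\Phi\in\sP_d$ and $\eps\geq0$. Put
  \[
    \sJ(f)=\int_{\R^d}\Phi\Big(\int_{\R^d}\psi(\ip xu)f(x)\dd x\Big)
    e^{-\eps|u|^2}\dd u .
  \]
  \begin{enumerate}
  \item[(i)] For each nonnegative integrable $f$, we have
    $\sJ(f)\leq\sJ(f^*)$.
  \item[(ii)] Assume that $\psi(t)=\Psi(t^2)$ for a profile $\Psi$,
    that $\eps\in(0,1]$, and that $f$ is bounded and vanishes for
    $|x|>R$. Then
    \[
      \sJ(f^*)-\sJ(f)\geq c_d\,\alpha^d\sigma
      \big(\det M(f)-\det M(f^*)\big)\geq0,
    \]
    where $c_d>0$ depends only on $d$, and $\alpha,\sigma$ are given by
    \eqref{eq:const} with $m=d-1$ and $\nu=f\dd x$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Start with the assumptions of (ii), allowing any $\eps>0$. Write
  $x=(a,y)$ and $u=v(-w,1)$ with $a,w\in\R^{d-1}$ and $y,v\in\R$. Then
  $\ip xu=v(y-\ip aw)$ and $\mathrm du=|v|^{d-1}\mathrm dw\,\mathrm dv$,
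  so that
  \[
    \sJ(f)=\int_\R J_v(f\dd x)\,|v|^{d-1}e^{-\eps v^2}\dd v .
  \]
  Here $J_v$, $v\neq0$, is the functional $J$ with $m=d-1$, the profile
  $\Psi(v^2\,\cdot)$, and $Q$ equal to $\eps v^2$ times the identity.
  Apply Theorem~\ref{th:fibre} with $\lambda$ being the Lebesgue
  measure on the ball of radius $R$; then $f^\sharp$ is a Steiner
  symmetral of $f$. We get $J_v(f\dd x)\leq J_v(f^\sharp\dd x)$ for all
  $v\neq0$. If $|v|\leq1$ and $\eps\leq1$, the constant $\kappa$ for
  $J_v$ is at least $\omega_{d-1}e^{-2}v^{2d}\alpha^d\sigma/(d-1)!$.
  Integration over $v$ gives $\sJ(f)\leq\sJ(f^\sharp)$ and, for
  $\eps\leq1$, the inequalities in (ii) with $f^\sharp$ in place of
  $f^*$.

  By rotation invariance, this applies to Steiner symmetrisation in any
  direction. Symmetrisation preserves the assumptions on $f$ and its
  integral. Moreover, $\sJ$ and $M$ are continuous in $L^1$ on
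  functions supported in the ball of radius $R$. Iterating and passing
  to the limit proves (ii), and also (i) under the present assumptions.

  It remains to remove these assumptions from (i). Let $\chi$ be a
  smooth probability density supported in $[0,1]$, and put
  $\Psi^{(n)}(r)=\min(\psi(\sqrt r),n)\one_{[0,n]}(r)$. The functions
  $\Psi_n(r)=\int\Psi^{(n)}(r+y/n)\chi(y)\dd y$ are profiles, and
  $\Psi_n(t^2)\uparrow\psi(t)$ for almost all $t$. Further,
  $f_n=\min(f,n)\one_{\{|x|\leq n\}}$ increases to $f$, and
  $f_n^*\leq f^*$. Apply the proven case to $\Psi_n$, $f_n$ and
  $\eps+1/n$, bound its right-hand side by $\sJ(f^*)$, and use monotone
  convergence on the left.
\end{proof}

Together with Proposition~\ref{prop:vol}, the case $\eps=0$ yields the
following.

\begin{corollary}\label{cor:spec}
  If $\xi$ has a density, then
  $V_d(\sS_\Phi(\xi))\leq V_d(\sS_\Phi(\xi^*))$ for each kernel $\psi$
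  and each $\Phi\in\sP_d$ with $\Phi(0)=0$.
\end{corollary}

\section{Isoperimetric inequalities}\label{sec:appl}

\subsection{$L^p$-intersection bodies}

\begin{theorem}\label{th:main}
  Let $d\geq2$ and $p\in(-1,0)$. If $\xi$ has a density, then
  $V_d(I_p\xi)\leq V_d(I_p\xi^*)$. Consequently, each Borel set $K$ of
  finite positive volume satisfies
  \begin{equation}\label{eq:main}
    V_d(K)\,V_d(I_pK)\leq\omega_d^2
    \left(\frac{\Gamma(\frac{p+1}2)\,\Gamma(\frac d2+1)}
      {\sqrt\pi\,\Gamma(\frac{d+p}2+1)}\right)^{d/|p|}.
  \end{equation}
  For bounded $K$, equality holds if and only if $K$ coincides, up to a
  null set, with an ellipsoid centred at the origin.
\end{theorem}
\begin{proof}
  With $\psi$ and $\Phi$ from Example~\ref{ex:moment}, \eqref{eq:C}
  shows that $V_d(\sS_\Phi(\xi))=C\,V_d(I_p\xi)$. The first claim is
  thus a special case of Corollary~\ref{cor:spec}. If $\xi$ is uniform
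  on $K$, then $\xi^*$ is uniform on the centred ball $B$ of the same
  volume. By \eqref{eq:equiv}, the left-hand side of \eqref{eq:main} is
  invariant under invertible linear maps. For the unit ball it equals
  $\omega_d^2(\E|\eta_1|^p)^{d/|p|}$, where $\eta_1$ is a coordinate of
  a uniform point of this ball, and the moment $\E|\eta_1|^p$ is the
  fraction in \eqref{eq:main}. This proves the inequality, with
  equality for centred ellipsoids.

  Now let $K$ lie in the centred ball of radius $R$, and let $f$ be the
  density of $\xi$. Put $\rho=16R^2$ and choose
  $s_0=(\rho+1)^{p/2}/2$ in Example~\ref{ex:moment}. Take a smooth
  nonincreasing function $\zeta$ which equals one on $[0,1]$ and
  vanishes on $[2,\infty)$. The profiles
  $\Psi_n(x)=(x+1/n)^{p/2}\zeta(x/n)$ increase to $x^{p/2}$. For
  $n\geq\rho$, they satisfy
  \[
    \Psi_n\geq2s_0,\qquad-\Psi_n'\geq\tfrac{|p|}2(\rho+1)^{p/2-1}
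    \qquad\text{on }[0,\rho].
  \]
  Since $\Phi^{(d)}(s)\geq\Phi^{(d)}(2s_0)>0$ for $s\geq2s_0$, the
  constants $\alpha$ and $\sigma$ are bounded away from zero uniformly
  in $n$. Apply Theorem~\ref{th:rearr}(ii) with $\Psi_n$ and
  $\eps=1/n$, and let $n\to\infty$. By monotone convergence and
  Proposition~\ref{prop:vol},
  \begin{equation}\label{eq:stab}
    V_d(I_pB)-V_d(I_pK)\geq c\,\big(\det M(f)-\det M(f^*)\big)
  \end{equation}
  with $c=c(d,p,R)>0$.

  Finally, choose $A$ with $\det A=1$ so that $AM(f)A^\top$ is a
  multiple of the identity. Then
  \[
    d\,(\det M(f))^{1/d}=\E|A\xi|^2\geq\E|\xi^*|^2
    =d\,(\det M(f^*))^{1/d}.
  \]
  The inequality is strict unless $AK=B$ up to a null set, because the
  two sets have equal volumes and $|x|$ is larger on $AK\setminus B$
  than on $B\setminus AK$. In view of \eqref{eq:stab}, this settles the
  case of equality.
\end{proof}

\begin{remark}
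  If the density of $\xi$ is at most $1/V_d(B)$ for a centred ball $B$,
  then $V_d(I_p\xi)\leq V_d(I_pB)$. Indeed, $I_p\xi^*$ is a ball whose
  radius increases with $\E|\xi^*|^p$, and under the density bound this
  moment is largest for the uniform distribution on $B$.
\end{remark}

\begin{remark}
  The known inequalities for $p>0$ from \cite{LZ,APPS} are also
  contained in Theorem~\ref{th:rearr}(i). Take $\psi(t)=(L-|t|^p)_+$
  and $\Phi(s)=e^{s-L}$, let $L\to\infty$ and then $\eps\downarrow0$,
  and note that
  $\int\exp(-\E|\ip\xi u|^p)\dd u=\Gamma(1+d/p)V_d(I_p\xi)$.
\end{remark}

\subsection{Polars of floating bodies}

Let $\xi$ be uniform on an origin symmetric convex body $K$. For
$t\in(0,1/2)$, the convex floating body $D_t(K)$ is the intersection of
all closed half-spaces containing at least the fraction $1-t$ of the
volume of $K$. By a theorem of Meyer and Reisner \cite{MR}, its support
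function at $u$ is the $(1-t)$-quantile of $\ip\xi u$. Hence, for the
kernel $\psi=\one_{[-1,1]}$, the set $\sS_s(\xi)$ is the polar body
$D_{(1-s)/2}(K)^o$ if $s<1$, and has zero volume if $s\geq1$.

\begin{corollary}\label{cor:float}
  If $K$ is an origin symmetric convex body and $B$ is the centred ball
  of the same volume, then, for all $\delta\in(0,1/2)$,
  \[
    \int_0^\delta V_d(D_t(K)^o)(\delta-t)^{d-2}\dd t
    \leq\int_0^\delta V_d(D_t(B)^o)(\delta-t)^{d-2}\dd t .
  \]
\end{corollary}
\begin{proof}
  Let $\Phi(s)=(s-1+2\delta)_+^{d-1}$ and
  $\Phi_n(s)=\int\Phi(s-y/n)\chi(y)\dd y$, where $\chi$ is a smooth
  probability density supported in $[0,1]$. Then $\Phi_n\in\sP_d$,
  $\Phi_n(0)=0$, and $\Phi_n'\uparrow\Phi'$ almost everywhere. Apply
  Corollary~\ref{cor:spec} and Proposition~\ref{prop:vol} to $\Phi_n$,
  pass to the limit, and substitute $s=1-2t$.
\end{proof}

Dividing by $\delta^{d-1}$ and letting $\delta\downarrow0$ recovers the
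Blaschke--Santal\'o inequality for symmetric bodies. In the plane, the
integration over $t$ cannot be omitted.

\begin{example}\label{ex:square}
  Let $K=[-1,1]^2$ and $u=(a,b)$ with $a\geq b\geq0$. The probability
  that $|\ip\xi u|\leq1$ equals $1/a$ if $a-b\geq1$, and
  $1-(a+b-1)^2/(4ab)$ if $a-b\leq1\leq a+b$. Thus, for small $s$, the
  set $\sS_s(\xi)$ is the square $[-1/s,1/s]^2$ with its corners cut
  off, the cut in the positive quadrant being
  \[
    a+b\leq 2/s-(1+\tau^2)/2+O(s),\qquad \tau=a-b\in[-1,1].
  \]
  Each cut removes the area
  $\frac14\int_{-1}^1(1-|\tau|)^2\dd\tau+O(s)=1/6+O(s)$, so that
  $V_2(\sS_s(\xi))=4/s^2-2/3+O(s)$. For the disc of area $4$, the
  corresponding area is $\pi^2/(4x^2)$, where
  $s=\frac2\pi(\arcsin x+x\sqrt{1-x^2})$, that is,
  $4/s^2-\pi^2/12+O(s^2)$. Since $\pi^2/12>2/3$, we have
  $V_2(D_t(K)^o)>V_2(D_t(B)^o)$ for $t$ close to $1/2$.
\end{example}

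\subsection{The $k$-plane transform}

For $1\leq k\leq d-1$, let $T_kf(E)$ be the integral of $f$ over the
affine $k$-plane $E$. Norms of $T_kf$ are taken with respect to the
motion invariant measure on such planes.

\begin{theorem}\label{th:kplane}
  For every real $q\in[k+1,d+1]$ and each nonnegative Borel function
  $f$ whose level sets $\{f>s\}$, $s>0$, have finite volume,
  $\|T_kf\|_q\leq\|T_kf^*\|_q$.
\end{theorem}
\begin{proof}
  By monotone convergence, we may assume that $f$ is bounded and has
  bounded support. Almost every plane is the graph of a map
  $x\mapsto Ax+v$ from $\R^k$ to $\R^{d-k}$. The invariant measure is
  proportional to $\det(I_k+A^\top A)^{-(d+1)/2}\dd A\dd v$, where
  $I_k$ is the identity matrix, and the volume element of the graph is
  $\det(I_k+A^\top A)^{1/2}\dd x$. Hence $\|T_kf\|_q^q$ is proportional
  to
  \begin{equation}\label{eq:graph}
    \int\Big(\int_{\R^k}f(x,Ax+v)\dd x\Big)^q
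    \det(I_k+A^\top A)^{-\eta}\dd A\dd v,\qquad\eta=\frac{d+1-q}2\geq0 .
  \end{equation}
  Let $w\in\R^k$ be the last row of $A$ and $b$ the last entry of $v$.
  Fix the remaining parts $A',v'$, and put $u=(w,b)\in\R^{k+1}$. With
  $S=I_k+A'^\top A'$,
  \[
    \det(I_k+A^\top A)^{-\eta}=(\det S)^{-\eta}\big(1+\ip{S^{-1}w}w\big)^{-\eta}.
  \]
  This is a positive mixture of the functions
  $e^{-\tau\ip{S^{-1}w}w}$, $\tau\geq0$, each of which is an increasing
  limit of weights $\gamma(u)=e^{-\ip{Qu}u}$ with positive definite
  $Q$. The inner integral in \eqref{eq:graph} equals
  \[
    N_g(u)=\int g(a,\ip au)\,\lambda(\mathrm da),
  \]
  where $g((x,1),y)=f(x,A'x+v',y)$, and $\lambda$ is the image under
  $x\mapsto(x,1)$ of the Lebesgue measure on a sufficiently large ball.

  Apply Theorem~\ref{th:fibre} to $g$ with $m=k+1$ and
  $\Phi(s)=(s+1/n)^q$. This function belongs to $\sP_{m+1}$, because
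  $q\geq m$. Use profiles such that $\Psi_n(t^2)=n\Psi_1(n^2t^2)$ has
  unit integral in $t$. The argument of $\Phi$ in $J$ is then the
  convolution of $N_g$ with $\Psi_n(t^2)$ in the variable $b$. It is
  uniformly bounded and converges to $N_g$ almost everywhere, and the
  same holds for $g^\sharp$. Therefore,
  $\int N_g^q\,\gamma\dd u\leq\int N_{g^\sharp}^q\gamma\dd u$ for all
  $Q$. Returning to \eqref{eq:graph}, we see that Steiner
  symmetrisation does not decrease $\|T_kf\|_q$.

  Let iterated Steiner symmetrals $f_n$ converge to $f^*$ in $L^1$. The
  functions $T_kf_n$ are uniformly bounded and converge to $T_kf^*$ in
  $L^1$ by Fubini's theorem, hence also in $L^q$.
\end{proof}

For $q\in(1,d+1]$, define $r$ by $d/r=k+(d-k)/q$. Baernstein and Loss
\cite{BL} conjectured that $\|T_kf\|_q/\|f\|_r$ is maximised by
\begin{equation}\label{eq:BL}
  f(x)=(1+|x|^2)^{-\frac k2-\frac d{2(q-1)}}.
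\end{equation}
This is known for $q=2$, for $k=2$ with integer $q$ \cite{BL}, and for
$q=d+1$, see \cite{Dro} and references therein. As observed in
\cite{BL}, for $k=2$ the radial problem reduces to an inequality of
Bliss. Theorem~\ref{th:kplane} supplies the reduction to radial
functions.

\begin{corollary}
  If $d\geq3$, $k=2$ and $q\in[3,d+1]$, then \eqref{eq:BL} maximises
  $\|T_2f\|_q/\|f\|_r$ over all nonzero $f\in L^r(\R^d)$.
\end{corollary}
\begin{proof}
  By Theorem~\ref{th:kplane} applied to $|f|$, it suffices to consider
  $f(x)=F(|x|^2)\geq0$. Up to constant factors, $\|f\|_r^r$ and
  $\|T_2f\|_q^q$ are then
  \[
    \int_0^\infty F(s)^rs^{d/2-1}\dd s\quad\text{and}\quad
    \int_0^\infty\Big(\int_s^\infty F\Big)^qs^{d/2-2}\dd s .
  \]
  Put $\theta=q/r-1=2(q-1)/d$, $y=s^{-1/\theta}$ and
  $g(y)=F(s)s^{1+1/\theta}$. Since $(1+1/\theta)(r-1)=d/2-1$, the two
  integrals are constant multiples of $\int_0^\infty g^r$ and
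  $\int_0^\infty(\int_0^yg)^qy^{\theta-q}\dd y$. Bliss's theorem
  \cite{Bliss} states that, for $1<r<q$, the ratio of the latter to
  $(\int_0^\infty g^r)^{q/r}$ is maximised by
  $g(y)=(1+y^\theta)^{-1-1/\theta}$. This corresponds to
  $F(s)=(1+s)^{-1-1/\theta}$, which is \eqref{eq:BL}.
\end{proof}

\subsection{Open problems}

The constant in \eqref{eq:stab} depends on $R$, and so our argument
does not describe equality in \eqref{eq:main} for unbounded sets. We
expect that no new cases arise.

Example~\ref{ex:square} is planar. We do not know whether
$V_d(D_t(K)^o)\leq V_d(D_t(B)^o)$ holds for each single level $t$ when
$d\geq3$.

Theorem~\ref{th:kplane} does not cover noninteger $q<k+1$. For
$q\in[k+1,d+1]$, it reduces the Baernstein--Loss conjecture to a
one-dimensional inequality for a fractional integral of order $k/2$,
which is not proved here for $k\neq2$.

\end{document}
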